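\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\LL}{\mathbb L}
\newcommand{\n}{\mathfrak n}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\title{A converse to Gersten's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a local domain is regular if its $K$-groups inject into those of its fraction field in all large degrees. This holds in every dimension for Noetherian $\Q$-algebras, for $F$-finite rings of characteristic $p$, and for complete rings of mixed characteristic with algebraically closed residue field. It also holds for local orders in number fields. For $d$-dimensional varieties over a number field or a perfect field of characteristic $p$, the single group $K_{d+1}$ suffices. When $d=1$, this is Geller's conjecture over these fields.
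\end{abstract}

\section{Introduction}

Let $A$ be a Noetherian local domain with fraction field $F$. Gersten's conjecture predicts that the maps $K_N(A)\to K_N(F)$ are injective when $A$ is regular. This is a theorem of Quillen and Panin when $A$ contains a field ([Q], [P]), and of Gersten for discrete valuation rings with finite residue field ([Ge]). Geller ([G]) asked about the opposite implication in dimension one.

\medskip\noindent{\bf Conjecture (Geller).} {\it If $\dim A=1$ and $K_2(A)\to K_2(F)$ is injective, then $A$ is regular.}\medskip

Geller treated seminormal rings, and Krishna ([K]) related the conjecture to torsion in K\"ahler differentials. Morrow ([Mo]) proved it in characteristic $p$ when the residue field is perfect and the normalisation is finite. For a singular curve in characteristic zero, he showed that injectivity fails in some degree $N\ge3$. For certain one-dimensional rings of mixed characteristic, he showed that injectivity on $K_2$ bounds the embedding dimension by $2$. All of this work uses the conductor square and concerns dimension one.

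In higher dimension, the established criteria for regularity are those of Vorst's conjecture ([CHW], [GH], [KST]), whose hypotheses involve all polynomial rings over $A$. We study the general question behind Geller's conjecture, namely whether the injectivity predicted by Gersten forces regularity. Recall that a ring of characteristic $p$ is {\it $F$-finite} if its Frobenius is a finite map.

\begin{theorem}\label{main}
Let $A$ be a Noetherian local domain of one of the following kinds.\\
(a) $A$ contains $\Q$.\\
(b) $A$ has characteristic $p$ and is $F$-finite.\\
(c) $A$ is complete, of mixed characteristic, with algebraically closed residue field.\\
(d) $A$ is one-dimensional, of mixed characteristic, with finite residue field and finite normalisation.\\
If $K_N(A)\to K_N(F)$ is injective for all sufficiently large $N$, then $A$ is regular.
\end{theorem}

The $K$-groups here have integral coefficients, and the singularities need not be isolated. Case (a) needs no excellence hypothesis. In equal characteristic one can often name a single degree that suffices.

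\begin{theorem}\label{single}
Let $A$ be a Noetherian local domain which is either $F$-finite of characteristic $p$, or essentially of finite type over a field of finite transcendence degree over $\Q$. Put $\delta=\dim_F\Omega^1_{F/\Z}$. Then $A$ is regular if and only if $K_{\delta+1}(A)\to K_{\delta+1}(F)$ is injective.
\end{theorem}

Theorem~\ref{main} and the results of Gersten, Quillen and Panin give the following.

\begin{corollary}
In cases (a), (b) and (d), the following are equivalent.\\
(i) $A$ is regular.\\
(ii) $K_N(A)\to K_N(F)$ is injective for all $N\ge0$.\\
(iii) $K_N(A)\to K_N(F)$ is injective for all $N\gg0$.
\end{corollary}

\noindent{\bf Remark.} In case (c) we claim only one implication. Counterexamples to Gersten's conjecture for ramified regular rings are given in the preprints [Fe] (finite coefficients) and [O] (integral coefficients). We do not prove Theorem~\ref{main} outside the four cases listed, and we make no claim about $K_2$ when $\delta>1$.\medskip

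The proof starts from the product of a top differential form with a divided power of a relation. Such classes were used to detect singularities in Hochschild homology in [AV] and [AI]. In characteristic zero we pass to $K$-theory by the method of [CHW]. The use of a symbol in Theorem~\ref{single} comes from [GH] and [KST].

Most of the work concerns large degrees in residue characteristic $p$. In Section~2 we lift these classes to topological cyclic homology. The main tool is an increasing filtration: on its lower part the Frobenius is invertible in high degrees, and on its upper part the Frobenius is contracting. In Section~3 we show that the lifts are torsion and vanish in \'etale $K$-theory. These two properties yield integral classes that die in $K_*(F)$.

\section{Some results on Hochschild and topological cyclic homology}

Tensor products and exterior powers are derived, and $\LL$ denotes the cotangent complex. A spectrum is {\it bounded above by $c$} if its homotopy vanishes in degrees $>c$. We begin with a form of the criterion of [AV] that needs no finiteness hypothesis over a field.

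\begin{lemma}\label{zero}
Let $B$ be a Noetherian $\Q$-algebra which is not regular. For all large $i$, the complex $\Lambda^i\LL_{B/\Q}$ has nonzero homology in some positive degree.
\end{lemma}
\pf We may assume that $B$ is local, with residue field $k$. Write $\widehat B=S/I$, where $S=k[[x_1,\dots,x_e]]$ has maximal ideal $\n$ and $0\ne I\subset\n^2$. Choose $f\in I\setminus\n I$ and put $H=S/f$.

Since $S$ is regular, $\LL_{S/\Q}$ is a flat module. Its completion $P$ is therefore the completion of a free module. The coordinates of $df\in P$ lie in $\n$ and tend to zero. Choose among them minimal generators $g_1,\dots,g_r$ of the ideal they generate. By Artin--Rees, the remaining coordinates are combinations of the $g_t$ with coefficients tending to zero. Hence $df=\sum g_te_t$, with $e_1,\dots,e_r\in P$ linearly independent modulo $\n$.

Let $C$ be the complex $H\to H^r$ in degrees $1,0$ given by $(g_t)$. It maps to the derived completion of $\LL_{H/\Q}$, and so to the derived completion $M$ of $\LL_{\widehat B/\Q}$. We have $H_0(M\otimes k)=P/\n P$ and $H_1(M\otimes k)=I/\n I$. Thus $C\otimes k\to M\otimes k$ is split injective, and so are its exterior powers.

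The lowest nonzero term of $\Lambda^{r+j}C$ is $\Lambda^r(H^r)\otimes\Gamma^j(H)$, in degree $j$. Its generator is a cycle with nonzero class modulo $\n$. So the completion of $\Lambda^{r+j}M$ has nonzero $H_j$. This is also the completion of $\Lambda^{r+j}\LL_{B/\Q}$, as one checks after tensoring with $k$. The derived completion of a discrete module has no homology above degree $e$, so every $j>e$ gives the assertion. \qed

For the rest of this section all spectra are completed at a prime $p$, and $\THH$ and $\TC$ remain $p$-completed afterwards. We write $\T$ for the circle and $L$ for $K(1)$-localisation. We use the formula
$$\TC(Y)=\fib(\can-\varphi:Y^{h\T}\to Y^{t\T})$$
of [NS], and put $\Psi(R)=\fib(\TC(R)\to L\TC(R))$.

Let $(S,\n,k)$ be a regular local ring of residue characteristic $p$. Assume that it is either $F$-finite of characteristic $p$, or complete of mixed characteristic with $k$ perfect. Fix
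$$0\ne I\subset\n^2,\qquad A=S/I,\qquad f\in I\setminus\n I,\qquad H=S/f.$$
Let $z_1,\dots,z_n$ be a regular system of parameters followed by lifts of a $p$-basis of $k$. Take $z_1=p$ if $p\notin\n^2$. We shall use the following known results.

\begin{itemize}
\item[(F1)] If $R=S$ or $R$ is perfectoid, the fibre of $\varphi:\THH(R)\to\THH(R)^{tC_p}$ is bounded above. See [Ma, Cor.~1.5] and [BMS, Prop.~6.2]; in characteristic $p$, combine [He, Thm.~B] with [AN, \S2].
\item[(F2)] Let $R$ be an excellent regular domain with $R/p$ $F$-finite. Suppose that $\dim R_{\mathfrak p}+\log_p[\kappa(\mathfrak p):\kappa(\mathfrak p)^p]\le d$ for all $\mathfrak p\ni p$. Then $\Psi(R)$ is bounded above by $d$ ([Ma, Thm.~1.4], [He]).
\item[(F3)] If $R$ is henselian along $p$, then $L\TC(R)\simeq LK(R)\simeq LK(R[1/p])$ ([BCM]). If moreover $R/p$ is Noetherian and $F$-finite, then $K_N(R;\Z_p)\cong\TC_N(R)$ for $N\gg0$ ([CMM, Thm.~C]).
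\end{itemize}

We use the cyclotomic structure on $\THH$ relative to a spherical polynomial ring ([BMS, \S11]), together with gradings ([AMMN, App.~A]). Grade $\widetilde H=S[s]/(sf)$ by giving $s$ weight one. Let $X_a$ be the weight $a$ part of $\THH(\widetilde H/\Sp[s])$. Multiplication by $s$ gives a filtration
$$\THH(S)=X_0\lra X_1\lra\cdots,\qquad X:=\mathrm{colim}\,X_a=\THH(H),$$
with compatible Frobenius maps $X_a\to X_{pa}^{tC_p}$.

The derived quotient $\widetilde H/s$ is the square-zero extension $S\oplus\Sigma S$. Consequently
\begin{equation}\label{gr}
X_a/X_{a-1}\simeq\THH(S)\wedge B_a,
\end{equation}
where $B_a$ is the weight $a$ part of the cyclic bar construction of the square-zero pointed monoid $S^0\vee S^1$. This is a finite $\T$-complex of dimension $2a$. Its $C_p$-fixed locus is the base point when $p\nmid a$. The Frobenius on (\ref{gr}) is induced by that of $\THH(S)$ and the homeomorphism $B_a\cong B_{pa}^{C_p}$.

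From now on, unadorned tensor products of $\THH(S)$-modules are over $\THH(S)$. Given $\ell\ge0$, put $m=p\ell+p-1$. For a bounded below cyclotomic $\THH(S)$-module $M$, define
$$Z(M)=\fib\big(\can-\varphi:(M\otimes X/X_\ell)^{h\T}\lra(M\otimes X/X_m)^{t\T}\big).$$

\begin{lemma}\label{segal}
Let $R$ be $S$ or a perfectoid $S$-algebra, and let $c$ be the bound in (F1). The fibre of
$$\TC(R\otimes_SH)/\TC(R)\lra Z(\THH(R))$$
is bounded above by $2\ell+c$.
\end{lemma}
\pf Put $Y_a=\THH(R)\otimes X_a$. The fibre in question is that of
$$\can-\varphi:(Y_\ell/Y_0)^{h\T}\lra(Y_m/Y_0)^{t\T}.$$
For a finite $C_p$-complex $B$ one has $(W\wedge B)^{tC_p}\simeq W^{tC_p}\wedge B^{C_p}$. By (\ref{gr}), weights prime to $p$ therefore contribute nothing to the target. So the map has a finite filtration with quotients
$$(Y_a/Y_{a-1})^{h\T}\lra(Y_{pa+p-1}/Y_{pa-1})^{t\T}\simeq(Y_{pa}/Y_{pa-1})^{t\T},\qquad1\le a\le\ell.$$
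On these quotients $\can$ is null, because $a\le pa-1$. The map $\varphi$ is obtained by taking homotopy fixed points of $\THH(R)\wedge B_a\to\THH(R)^{tC_p}\wedge B_a$. Its fibre is thus bounded above by $2a+c$. \qed

We next isolate the forms of top degree. Define cyclotomic $\THH(S)$-modules
$$Q_j=\fib\big(\THH(S)\to\THH(S/\Sp[z_j])\big),\qquad D_j=Q_1\otimes\cdots\otimes Q_j.$$
They come with maps $D:=D_n\to D_{n-1}\to\cdots\to D_0=\THH(S)$. Put $U=\THH(S/\Sp[z_1,\dots,z_n])$. For a nonzero quotient $R$ of $S$, put $T(R)=\THH(R)\otimes_Rk$.

\begin{lemma}\label{even}
(i) $\pi_*U=S[u]$ with $|u|=2$. Forgetting the circle action, $D\simeq\Sigma^nU$ as a $\THH(S)$-module.\\
(ii) The homotopy groups of $U\otimes X_a$ and $U\otimes X$ are finite $S$-modules and vanish in odd degrees. The map $U\otimes X_a\to U\otimes X$ is surjective on homotopy in degrees $\le2a$.\\
(iii) If $p$ divides $b+1$, then $D\otimes T(S)\to T(S)$ is injective on $\pi_{n+2b}(D\otimes T(S))\cong k$.
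\end{lemma}
\pf (i) The homotopy groups of $U$ are finite over $S$ by [DM]. The ring $U\otimes_Sk$ is $\THH$ of $k$ relative to a $p$-basis, so its homotopy is $k[u]$ by B\"okstedt's theorem ([B\"o]). Nakayama's lemma gives $\pi_*U=S[u]$.

The module $D$ is obtained by base change from the total fibre of the cube of complexes $HH(\Z[z]/\Z[z_J])$, for $J\subset\{1,\dots,n\}$. This total fibre is $\Sigma^n\Omega^n_{\Z[z]}\simeq\Sigma^n\Z[z]$ as a module over $HH(\Z[z]/\Z)$. The second assertion follows.

(ii) Modulo $u$, the module $U\otimes X_a$ is the weight $a$ part of $HH(\widetilde H/S[s])$. The homotopy of $HH(\widetilde H/S[s])$ is a divided power algebra over $\widetilde H$ on one class of degree $2$ and weight $1$. In weight $a$ we thus get $H$ in degrees $0,2,\dots,2a-2$ and $S$ in degree $2a$. For $X$ we get $H$ in every even degree $\ge0$. The assertions hold modulo $u$, and follow by induction on the degree.

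(iii) The Postnikov filtration of $HH(\Z[z]/\Z)$ induces a finite multiplicative filtration of $T(S)$. Its last step is $D\otimes T(S)$, and its spectral sequence starts from $k[u]\otimes\Lambda(dz_1,\dots,dz_n)$. The $dz_j$ are permanent cycles.

If $p\in\n^2$, then $\pi_1T(S)=\Omega^1_S/\n\Omega^1_S$ has dimension $n$. So $u$ is a permanent cycle too, and the spectral sequence degenerates.

If $z_1=p$, then $\THH(\Z[z_2,\dots,z_n])\to\THH(S)$ becomes a filtered equivalence after base change to $k$. The variables $z_2,\dots,z_n$ contribute an exterior algebra, so it suffices to treat $\Z$ with the coordinate $p$. In that case the filtration is a cofibre sequence
$$\Sigma k[u]\lra\THH(\Z)\otimes_\Z k\lra k[u].$$
By [B\"o], the middle term is nonzero in each degree $2pe-1$ with $e\ge1$. These odd classes must come from the left term. \qed

The next lemma solves the equation $\varphi=\can$ modulo a lower part of the filtration.

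\begin{lemma}\label{lift}
Let $E$ be a cyclotomic spectrum and $\iota:E'\to E$ a $\T$-equivariant map. Suppose that the homotopy groups of $E$ and $E'$ lie in degrees $n+2b$ with $b\ge0$, and are $p$-complete with bounded $p$-power torsion. Let $N=n+2i$, and suppose that $\iota$ is surjective on homotopy in degrees $\le N$. Then every element of $\pi_NE$ lifts to an $x\in\pi_NE^{h\T}$ with
$$\varphi(x)-\can(x)\in\iota(\pi_NE'^{t\T}).$$
\end{lemma}
\pf Let $\lambda$ be the character $t\mapsto t^p$ of $\T$. Put
$$P_r^b=\pi_N(S^{-r\lambda}\wedge\tau_{\ge n+2b}E)^{t\T},$$
and define $P'^b_r$ in the same way from $E'$. By parity, the $P^b_r$ form a complete filtration of $P^0_r$ with quotients $\pi_{n+2b}E$. Hence
\begin{equation}\label{split}
P^0_r=\iota P'^0_r+P^{i+1}_r.
\end{equation}
The map $\can$ identifies $\pi_NE^{h\T}$ with $P^i_0$, because $\Sigma(\tau_{\ge N}E)_{h\T}$ is $(N+1)$-connective. The forgetful map to $\pi_NE$ is then reduction modulo $P_0^{i+1}$.

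The Euler class of $\lambda$ gives maps $\epsilon:P^b_r\to P^b_{r-1}$. On each Postnikov layer this is $p$ times an isomorphism. Thus, for both $E$ and $E'$,
\begin{equation}\label{euler}
\epsilon P^b_r\subset pP^b_{r-1}+P^{b+1}_{r-1}.
\end{equation}
We also have
\begin{equation}\label{frob}
\varphi(P_0^{i+r})\subset\epsilon^rP^0_r.
\end{equation}
Indeed, an element of the left side comes from the $\T/C_p$-homotopy fixed points of $\tau_{\ge N+2r}(E^{tC_p})$. It therefore vanishes on the $(2r-2)$-skeleton of $B(\T/C_p)$. So it lifts to the homotopy fixed points of $S^{-r\lambda}\wedge E^{tC_p}$, which are $(S^{-r\lambda}\wedge E)^{t\T}$ by [NS, Lemma~II.4.2].

Set
$$G^\nu=\sum_{e+b=\nu}p^eP_0^{i+1+b},\qquad G'^\nu=\sum_{e+b=\nu}p^eP'^b_0\qquad(e,b\ge0).$$
Apply (\ref{frob}) with $r=b+1$, then (\ref{split}) and (\ref{euler}). This gives
$$\varphi(G^\nu)\subset G^{\nu+1}+\iota G'^{\nu+1}.$$
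Choose any lift $x_0\in P^i_0$ of the given element. Write $\varphi(x_0)-x_0=y_0+\iota w_0$, and inductively $\varphi(y_\nu)=y_{\nu+1}+\iota w_{\nu+1}$, with $y_\nu\in G^\nu$ and $w_\nu\in G'^\nu$.

All these groups are complete for the topology defined by $p$ and the filtration. The map $\varphi$ is continuous by (\ref{euler}) and (\ref{frob}). So $x=x_0+\sum y_\nu$ is a lift, and $\varphi(x)-x=\iota\sum w_\nu$. \qed

It remains to detect classes after passing from the hypersurface $H$ to $A$.

\begin{lemma}\label{detect}
There are $\THH(S)$-linear maps $\rho_j:\THH(A)\to\Sigma^{2j}T(S)$, for $j\ge1$, such that for every finite set $J$ of indices the induced map
$$D\otimes X\lra\bigoplus_{j\in J}\Sigma^{2j}D\otimes T(S)$$
is surjective on homotopy groups.
\end{lemma}
\pf We first construct a $T(S)$-linear retraction $r:T(A)\to T(S)$. Since $I\subset\n^2$, it suffices to do this for $S/\n^2$. If $x$ denotes the regular system of parameters, then $S/\n^2=S\otimes_{\Sp[x]}\Sp[x]/(x)^2$. Hence
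$$T(S/\n^2)=T(S)\otimes_\Lambda\Lambda',\qquad\Lambda=k\otimes_{k[x]}k,\qquad\Lambda'=k\otimes_{k[x]/(x)^2}k.$$
On homotopy, $\Lambda\to\Lambda'$ is the inclusion of an exterior algebra in a shuffle algebra as a Hopf subalgebra. By Milnor--Moore, $\Lambda'$ is free over $\Lambda$ with $1$ in a basis. This gives $r$.

For a nonzero quotient $R$ of $S$, put
$$C(R)=T(R)\otimes_{T(S)}k=HH(R/S)\otimes_Rk=k\otimes_{R\otimes_Sk}k.$$
The $1$-truncation of $A\otimes_Sk$ is $k\oplus\Sigma(I/\n I)$. A linear form on $I/\n I$ sending $f$ to $1$ therefore gives an algebra retraction of $H\otimes_Sk\to A\otimes_Sk$. So $C(H)$ is a retract of $C(A)$. Choose $k$-linear maps $\chi_j:C(A)\to\Sigma^{2j}k$ which are nonzero on $\pi_{2j}C(H)\cong k$.

The pinch map of the circle gives a coproduct on $T(A)$. Define $\rho_j$ as the composite
$$\THH(A)\to T(A)\to T(A)\otimes_kT(A)\to T(A)\otimes_kC(A)\xrightarrow{r\otimes\chi_j}\Sigma^{2j}T(S).$$
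The map $T(A)\to T(A)\otimes_kC(A)$ is $T(S)$-linear by naturality, since $C(S)=k$. By the counit identity, $\rho_j$ becomes $\chi_j$ after base change along $\THH(S)\to S$.

Thus the $U$-linear map $U\otimes X\to\bigoplus_{j\in J}\Sigma^{2j}U\otimes_Sk$ is surjective on homotopy modulo $u$. Both sides are even, so the map is itself surjective on homotopy. Now apply Lemma~\ref{even}(i). \qed

Take $N=n+2i$ and $\ell=\lfloor i/p\rfloor$, so that $m\ge i$. Let
$$\Gamma_N\subset\pi_N(\TC(H)/\TC(S))$$
consist of the classes whose image in $\pi_NZ(\THH(S))$ comes from $\pi_NZ(D)$. We can now state the main result of this section.

\begin{theorem}\label{classes}
For all large $i$, there is a map from $\TC(A)/\TC(S)$ to a $k$-module spectrum under which the image of $\Gamma_N$ contains a $k$-subspace of dimension $\lfloor(i-\ell)/p\rfloor$.
\end{theorem}
\pf Take $J=\{\ell+1,\dots,i\}$. By (\ref{gr}), $X_\ell$ is built from free $\THH(S)$-cells of dimension $\le2\ell$. For $j\in J$, connectivity shows that $\rho_j$ descends to $\THH(A)/\THH(S)$ and is null on $X_\ell/X_0$. We obtain
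$$\rho=(\rho_j):\TC(A)/\TC(S)\lra\bigoplus_{j\in J}\Sigma^{2j}T(S).$$

Let $\xi\in\pi_N(D\otimes X)$. By Lemma~\ref{even}, we may apply Lemma~\ref{lift} to $D\otimes X_m\to D\otimes X$. It produces a class in $\pi_NZ(D)$ lifting the image of $\xi$ in $\pi_N(D\otimes X/X_\ell)$.

Since $N-2\ell\to\infty$, Lemma~\ref{segal} shows that the image of this class in $\pi_NZ(\THH(S))$ comes from some $\gamma\in\Gamma_N$. The classes $\gamma$ and $\xi$ agree in $\pi_N(X/X_\ell)$, so $\rho(\gamma)=\rho(\xi)$.

By Lemmas~\ref{detect} and \ref{even}(iii), the elements $\rho(\xi)$ include a line in the $j$-th summand whenever $p$ divides $i-j+1$. There are $\lfloor(i-\ell)/p\rfloor$ such $j$. \qed

\section{Descent in $K$-theory and cyclic homology}

In this section $(A,k)$ is a Noetherian local ring which is either $F$-finite of characteristic $p$, or complete of mixed characteristic with $k$ perfect. In particular, $A$ is excellent. Let $Y$ be an $A$-scheme of finite type. For $y\in Y$ lying over $\mathfrak p$, put
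$$\delta(y)=\log_p[k:k^p]+\dim A/\mathfrak p+\mathrm{trdeg}\,\kappa(y)/\kappa(\mathfrak p),\qquad\delta(Y)=\max_y\delta(y).$$
This function drops by one under immediate specialisation. At points of characteristic $p$ it equals $\log_p[\kappa(y):\kappa(y)^p]$, by Kunz's formula.

\begin{lemma}\label{alter}
Let $E$ be a cdh sheaf of spectra on $A$-schemes of finite type. Suppose that pullback along finite flat surjections is injective on $\pi_*E$. If $E(Y)$ is bounded above by $c$ for all regular affine $Y$ with $\delta(Y)\le d$, then the same holds for all $Y$ with $\delta(Y)\le d$.
\end{lemma}
\pf We use induction on $\delta(Y)$. Let $N>c$. By induction and the Mayer--Vietoris sequence of an abstract blow-up, $\pi_NE(Y)$ injects under any modification of $Y_{\rm red}$. So we may take $Y$ integral. By Raynaud--Gruson flattening and the hypothesis on finite flat maps, $\pi_NE(Y)$ then injects into $\pi_NE(Y')$ for every alteration $Y'\to Y$.

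The alterations with function field inside a fixed algebraic closure form a cofiltered system. Their Zariski descent spectral sequences are concentrated in cohomological degrees $\le\dim Y$. The colimit is a spectral sequence
$$H^s(\varprojlim Y',\mathcal E_t)\Longrightarrow\varinjlim\pi_{t-s}E(Y'),$$
where $\mathcal E_t$ is the colimit of the $t$-th homotopy sheaves.

Let $W\subset Y'$ be open. By Gabber's weak local uniformisation ([ILO, Exp.~VII, Thm.~1.1 and Exp.~II, \S3.2]), some alteration of $W$ has an open cover whose members map to $W$ through regular schemes generically finite over $W$. This alteration extends to one of $Y'$. Hence $\mathcal E_t=0$ for $t>c$, and the lemma follows. \qed

A localising invariant $E$ is {\it truncating} if $E(R)\simeq E(\pi_0R)$ for connective $R$. Such invariants are cdh sheaves ([LT, Thm.~E]). The condition on finite flat maps holds for every rational functor which is additively functorial in exact functors of perfect complexes. Indeed, pullback followed by pushforward is then multiplication by a unit of $K_0(Y)\otimes\Q$.

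\begin{corollary}\label{torsion}
If $Y$ is of finite type over $A/p$, then $K_N(Y;\Z_p)$ and $\TC_N(Y)$ are torsion groups for $N>\delta(Y)$.
\end{corollary}
\pf On $\mathbb F_p$-algebras, $K(-;\Z_p)[1/p]$ is truncating ([LT, \S2]). So is $\TC[1/p]$, because the fibre of the cyclotomic trace is truncating. For regular affine $Y$, both vanish above $\delta(Y)$: use [GL] and localisation for $K$-theory, and [He] for $\TC$. Now apply Lemma~\ref{alter}. \qed

\begin{lemma}\label{rational}
If $A$ has mixed characteristic and $A[1/p]$ is regular, then $\pi_N\Psi(A)$ is torsion for $N\gg0$.
\end{lemma}
\pf Write $\mathcal H=\THH[1/p]$. The Beilinson fibre square of [AMMN] gives a cofibre sequence
$$\Sigma\mathcal H(R)_{h\T}\lra\TC(R)[1/p]\lra\TC(R/p)[1/p].$$
Its first map is natural in the bounded below cyclotomic spectrum $\THH(R)$. Composing with the boundary map of the norm sequence, we obtain natural maps
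$$\Sigma^{-1}\mathcal H^{t\T}\xrightarrow{\ \alpha\ }\TC[1/p]\xrightarrow{\ \beta\ }(L\TC)[1/p].$$

The last functor is truncating on $\Z$-algebras (see [Ma, \S2]). So is the first, by the following variant of Goodwillie's argument (compare [Bo]). For each square-zero extension in the Postnikov tower of a connective ring, relative $\THH$ has a filtration of increasing connectivity whose quotients are induced from finite subgroups of $\T$. After inverting $p$, these quotients have zero Tate construction. The Tate construction commutes with towers of increasing connectivity, which proves the claim. Thus the cofibre of $\beta\alpha$ is a sheaf of the kind considered in Lemma~\ref{alter}.

Let $R$ be of finite type over $A$, with $R[1/p]$ regular and $\delta(R)\le d:=\dim A$. We claim that the cofibre of $\alpha(R)$ is bounded above in terms of $d$. By Corollary~\ref{torsion}, it suffices to bound $\mathcal H(R)$.

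The $p$-completed cotangent complex $\widehat\LL_R$ has finite homology modules over $\widehat R$ ([DM]), and $\widehat R[1/p]$ is regular by excellence. Let $\mathfrak q$ be a maximal ideal of $\widehat R[1/p]$. The image $O$ of $\widehat R$ in $\kappa(\mathfrak q)$ is finite over a Cohen ring, so $\widehat\LL_O[1/p]$ is discrete. The transitivity triangle shows that $\widehat\LL_R\otimes\kappa(\mathfrak q)$ is an extension of it by $\mathfrak q/\mathfrak q^2$. Hence $\widehat\LL_R[1/p]$ is projective of rank $\le d$. The Hochschild--Kostant--Rosenberg filtration now bounds $\mathcal H(R)$ above by $d$.

For regular $R$, the cofibre of $\beta$ is also uniformly bounded above, by (F2). Lemma~\ref{alter} therefore shows that $\beta\alpha$ is an isomorphism in large degrees for $A$. The claim says the same of $\alpha$, so it holds for $\beta$. \qed

\begin{lemma}\label{etale}
In the setting of Theorem~\ref{classes}, suppose that $S$ has mixed characteristic and $k$ is algebraically closed. Then $\Gamma_N$ maps to zero in $\pi_NL(\TC(H)/\TC(S))$.
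\end{lemma}
\pf By Gabber--Orgogozo ([GO], in particular \S6), the scheme $\mathrm{Spec}\,S[1/p]$ and its residue fields have $p$-cohomological dimension $\le n$.

For an $S$-algebra $R$, let $\mathcal K(R)$ be the cofibre of the map from the periodic $p$-adic \'etale $K$-theory of $R[1/p]$ to that of $(R/f)[1/p]$. We use the Postnikov complete form of this theory. Modulo $p^r$, the homotopy sheaves of the cofibre are $j_!\mu_{p^r}^{\otimes b}$ in degree $2b+1$, where $j$ is the inclusion of the locus $f\ne0$. By (F3) and Thomason's theorem (see [CM]),
$$L(\TC(H)/\TC(S))\simeq\mathcal K(S).$$

Choose an $\mathrm{arc}_p$-hypercover $S\to R^\bullet$ whose terms are products of valuation rings of complete algebraically closed nonarchimedean extensions of $\Q_p$. These rings are perfectoid. Torsion \'etale cohomology of the generic fibre satisfies $\mathrm{arc}_p$-descent ([BM, Cor.~6.17]), so $\mathcal K(S)\simeq\mathrm{Tot}\,\mathcal K(R^\bullet)$.

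The connected components of $\mathrm{Spec}\,R^s$ are spectra of absolutely integrally closed valuation rings. Hence the sheaves above have no higher cohomology on $R^s[1/p]$. The spectral sequence of the totalisation therefore has
$$E_2^{s,2b}=0,\qquad E_2^{s,2b+1}=H^s(S[1/p],j_!\Z_p(b)).$$
These groups vanish for $s>n$; there is no $\varprojlim^1$ term in degree $n+1$, because $H^n$ is right exact. Since $N\equiv n\pmod2$, the column $s=n$ contributes nothing to $\pi_N$ either. So it suffices to show that the image of $\Gamma_N$ has filtration $\ge n$.

By Lemma~\ref{segal} and (F3), there are compatible maps $Z(\THH(R))\to\mathcal K(R)$ for $R=S$ and $R=R^s$. By the definition of $\Gamma_N$, its image in $\pi_N\mathrm{Tot}\,\mathcal K(R^\bullet)$ therefore factors through the $n$ maps
$$Z(D_n\otimes\THH(R^\bullet))\lra\cdots\lra Z(D_0\otimes\THH(R^\bullet)).$$

Each $z_j$ has compatible $p$-power roots in $R=R^s$. By [BMS, \S11], the composite
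$$\THH(R)\lra\THH(R/\Sp[z_j])\lra\THH(R/\Sp[z_j^{1/p^\infty}])$$
is then an equivalence. So $Q_j\otimes\THH(R)\to\THH(R)$ is null as a map of cyclotomic $\THH(R)$-modules. Each of the $n$ maps is thus zero on the homotopy groups of every cosimplicial term. Such a map raises the filtration on the totalisation by at least one, which finishes the proof. \qed

\section{Proofs of the main theorems}

We shall use the following observation twice. For any spectrum $Y$, a $p$-power torsion class in $\pi_N(Y^\wedge_p)$ is the Bockstein of a class in $\pi_{N+1}(Y/p^r)$. It therefore lifts to a $p$-power torsion class in $\pi_NY$.

\medskip\noindent{\bf Proof of Theorem~\ref{main}.} Suppose that $A$ is not regular. We show that $K_N(A)\to K_N(F)$ has a nonzero kernel for infinitely many $N$.

\medskip\noindent{\bf Case (a).} Let $\Phi=\fib(K\to KH)$. Since $\Phi(F)=0$, it suffices to prove the following.

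\smallskip\noindent{\bf Claim.} {\it If $B$ is a Noetherian $\Q$-algebra which is not regular, then the image of $\pi_N\Phi(B)\to K_N(B)$ is not a torsion group for infinitely many $N$.}\smallskip

For schemes of finite type over $\Q$, the Chern character gives
\begin{equation}\label{cdh}
\Phi\simeq\fib(HC^-\lra L_{\rm cdh}HC^-)
\end{equation}
by [CHSW] and [CHW]. There is a natural decomposition $HC^-\simeq\prod_i\Sigma^{2i}\mathcal F^i$, where $\mathcal F^i$ is the $i$-th step of the completed Hodge filtration on derived de Rham cohomology ([Lo, Ch.~4]). Its terms satisfy $\mathcal F^i/\mathcal F^{i+1}=\Sigma^{-i}\Lambda^i\LL$.

On a smooth scheme $Y$, both $\mathcal F^i$ and $L_{\rm cdh}\mathcal F^i$ equal $R\Gamma(Y,\Omega^{\ge i})$. Resolution of singularities and induction on dimension give two facts about an arbitrary $Y$ of finite type:
\begin{equation}\label{range}
H^a(L_{\rm cdh}\mathcal F^i(Y))=0\ \text{ if }a<i,\qquad L_{\rm cdh}\mathcal F^i(Y)=0\ \text{ if }i>\dim Y.
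\end{equation}

Let $\mathcal G^i=\varinjlim\mathcal F^i(R)$, taken over the finitely generated subalgebras $R\subset B$. By (\ref{cdh}) and (\ref{range}), every element of $H^a(\mathcal G^i)$ with $a<i$ is the Chern character of an element of $\pi_{2i-a}\Phi(B)$. This Chern character factors through $K_{2i-a}(B)$, because $K$-theory commutes with filtered colimits.

If the claim were false, we would get $H^a(\mathcal G^i)=0$ for all $a<i$ and all large $i$. Then $\Lambda^i\LL_{B/\Q}=\Sigma^i(\mathcal G^i/\mathcal G^{i+1})$ would be discrete for large $i$, contradicting Lemma~\ref{zero}.

\medskip\noindent{\bf Case (b).} By [Ga, Rem.~13.6], $A$ is a quotient of an $F$-finite regular local ring $S$. After cutting $S$ down by parameters, we are in the setting of Section~2. Since $\TC(S)$ is bounded above, Theorem~\ref{classes} and (F3) give $K_N(A;\Z_p)\ne0$ for all large $N\equiv n\pmod2$.

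This group is torsion by Corollary~\ref{torsion}. Hence $K_N(A)$ has nonzero $p$-torsion. But $K_N(F)$ has none, by [GL].

\medskip\noindent{\bf Case (c).} Suppose first that $A[1/p]=A\otimes\Q$ is not regular. The Nil groups commute with localisation at integers ([W]), so $\Phi(A)\otimes\Q\simeq\Phi(A\otimes\Q)$. The claim in case (a) then gives the result.

Now suppose that $A[1/p]$ is regular. Choose a minimal Cohen presentation $A=S/I$, and let $N\equiv n\pmod2$ be large. Theorem~\ref{classes} gives a class $\gamma\in\Gamma_N$ with nonzero image in $\pi_N(\TC(A)/\TC(S))$. By Lemma~\ref{etale}, it lifts to $\pi_N(\Psi(H)/\Psi(S))$, which is $\pi_N\Psi(H)$ by (F2). We obtain a class in $\pi_N\Psi(A)$ with nonzero image in $\TC_N(A)$. It is $p$-power torsion by Lemma~\ref{rational}.

Put $\Psi'=\fib(K\to LK)$. By (F3), the $p$-completion of $\Psi'(A)$ agrees with $\Psi(A)$ in large degrees. So our class lifts to a $p$-power torsion element $\gamma'\in\pi_N\Psi'(A)$, whose image in $K_N(A)$ is nonzero.

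The field $F$ has finite $p$-cohomological dimension ([GO]). By the Lichtenbaum--Quillen theorem of Rost and Voevodsky (see [CM, Thm.~1.2]), $\Psi'(F)/p$ is bounded above. Hence $\pi_N\Psi'(F)$ has no $p$-torsion, and $\gamma'$ dies in $K_N(F)$.

\medskip\noindent{\bf Case (d).} Suppose that $K_N(A)\to K_N(F)$ is injective for all large $N$. Let $B$ be the normalisation of $A$, let $\mathfrak c$ be the conductor, and put $\Theta=\fib(K(A)\to K(B))$. By pro-excision ([Mo, \S1]), $\pi_N\Theta$ is isomorphic to the pro-group
$$\{\pi_N\fib(K(A/\mathfrak c^r)\to K(B/\mathfrak c^r))\}_r.$$
The higher $K$-groups of finite rings are finite, so $\pi_N\Theta$ is finite for $N\ge1$.

The fibre of the cyclotomic trace is truncating, and its $p$-completion is bounded above on finite fields. Consequently $\pi_N\Theta$ surjects onto $\pi_N\fib(\TC(A)\to\TC(B))$ for large $N$. By assumption $\pi_N\Theta\to K_N(A)$ is zero, so $\TC_N(A)$ injects into $\TC_N(B)$.

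By (F2) and (F3), the latter group is $\pi_NLK(\widehat B[1/p])$ for large $N$. The ring $\widehat B[1/p]$ is a finite product of $p$-adic fields, and these have finite mod $p$ Galois cohomology. So this group is generated over $\Z_p$ by a number of elements independent of $N$. The same then holds for $\TC_N(A)=\TC_N(\widehat A)$.

Let $V$ be the cofibre of an Adams self-map of $\Sp/p$, so that $V\wedge L(-)=0$. Take a minimal Cohen presentation $\widehat A=S/I$. By (F2), $V\wedge\TC(S)$ is bounded above. The groups
$$\pi_N\big(V\wedge(\TC(\widehat A)/\TC(S))\big)$$
therefore have bounded order for large $N$.

For a $k$-module spectrum $Y$, the bottom cell of $V$ induces an injection $\pi_NY\to\pi_N(V\wedge Y)$. So Theorem~\ref{classes} shows that these orders are unbounded, a contradiction. \qed

\noindent{\bf Proof of Theorem~\ref{single}.} If $A$ is regular, the map is injective by [P]. Suppose that $A$ is not regular, and let $\mathfrak m$ and $k$ be its maximal ideal and residue field. In both characteristics,
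$$\dim_k\Omega^1_A/\mathfrak m\Omega^1_A=\mathrm{edim}\,A+\dim_k\Omega^1_k>\dim A+\dim_k\Omega^1_k=\delta.$$
Choose units $b_0,\dots,b_\delta$ whose differentials are linearly independent modulo $\mathfrak m$.

In characteristic zero, the subring $R=\Q[b_0,\dots,b_\delta]$ has dimension $\le\delta$. The top form on the polynomial ring in $\delta+1$ variables gives a class in $H^{\delta+1}(\mathcal F^{\delta+1}(R))$. By (\ref{cdh}) and (\ref{range}), this class lifts to $\pi_{\delta+1}\Phi(R)$. The resulting element of $K_{\delta+1}(A)$ dies in $K_{\delta+1}(F)$. It is nonzero, because its Dennis trace is $db_0\wedge\cdots\wedge db_\delta\ne0$.

In characteristic $p$, consider the symbol $\{b_0,\dots,b_\delta\}$. Its Dennis trace is the product of the classes $db_j/b_j$. This trace pairs nontrivially with the cup product of derivations $A\to k$ dual to the $db_j$. Hence $K_{\delta+1}(A;\Z_p)\ne0$, and this group is torsion by Corollary~\ref{torsion}. So $K_{\delta+1}(A)$ has nonzero $p$-torsion, which dies in $K_{\delta+1}(F)$ by [GL]. \qed

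\end{document}
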